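\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\WF}{WF}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\K}{\mathcal K}
\newcommand{\lh}{|\log h|}

\title{Convex obstacles in three dimensions have a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Laplacian outside any finite union of smooth strictly convex obstacles in $\R^3$ satisfying the no-eclipse condition has a resonance-free strip. Nothing is assumed about the topological pressure or the expansion rates. The proof rests on a fractal uncertainty principle for sets which may contain long thin tubes, applied repeatedly in charts that follow these tubes.
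\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $\mathcal O_1,\dots,\mathcal O_J\subset\R^3$ be disjoint compact convex bodies whose boundaries are $C^\infty$ and have positive curvature. We assume the \emph{no-eclipse condition}: no obstacle meets the convex hull of the union of two others. Let $\Omega$ be the complement of the obstacles and $\Delta_\Omega$ its Dirichlet Laplacian. The resolvent
$$
R(\lambda)=(-\Delta_\Omega-\lambda^2)^{-1}:L^2_{\rm comp}(\Omega)\to L^2_{\rm loc}(\Omega)
$$
continues meromorphically from $\{\Im\lambda>0\}$ to $\mathbb C$. Its poles are called \emph{resonances}.

\begin{theo}\label{t:gap}
There exists $\gamma>0$ such that only finitely many resonances lie in $\{\Im\lambda\ge-\gamma\}$. Moreover, for each $\chi\in C_0^\infty(\R^3)$ there exists $C$ such that
\begin{equation}\label{e:res}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\le|\lambda|^C\quad\text{for }|\Re\lambda|\ge C,\ -\gamma\le\Im\lambda\le1.
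\end{equation}
\end{theo}

Since there are no real resonances, the usual contour deformation turns Theorem~\ref{t:gap} into exponential decay of local energy for waves in $\Omega$, with a finite loss of derivatives, as in \cite{Ik88}. The maximum principle argument of Burq \cite{Bu} then gives $\|\chi R(\lambda)\chi\|=O(|\lambda|^{-1}\log|\lambda|)$ for large real $\lambda$.

For two obstacles Theorem~\ref{t:gap} is due to Ikawa \cite{Ik83}; see also G\'erard \cite{Ge}. For more obstacles Ikawa \cite{Ik88} proved it under the \emph{pressure condition} $P(1/2)<0$, which says that the trapped set is thin. The same condition appears in the work of Gaspard--Rice \cite{GR} and Nonnenmacher--Zworski \cite{NZ}. Petkov--Stoyanov \cite{PS} went slightly beyond the pressure bound, under further dynamical assumptions in dimensions above two. Zworski \cite[Conjecture~3]{Zw17} conjectured that no pressure condition is needed for hyperbolic trapped sets. Theorem~\ref{t:gap} confirms this in Ikawa's setting. It applies for instance to the four-sphere scatterer of \cite{EMW} at every separation allowed by the no-eclipse condition.

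In the plane the pressure condition was removed by Vacossin \cite{Va}. He used the \emph{fractal uncertainty principle} of Dyatlov--Zahl and Bourgain--Dyatlov \cite{DZ,BD}, following its application to eigenfunctions by Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite{DJN}. In higher dimensions this principle fails for a pair of orthogonal lines. Cohen \cite{Co} proved it when one of the sets is porous on lines. The applications known to us use either conformal expansion \cite{KM,JZZ1}, or a single fastest direction \cite{DJe,ADM,Cu}, or the explicit form of a baker's map \cite{JZZ2}. Billiards in $\R^3$ have none of these features. Their trapped sets need not be porous on lines, the fastest direction may change along an orbit, and the invariant foliations are in general only H\"older continuous.

We deduce Theorem~\ref{t:gap} from a result on open quantum maps.

\begin{theo}\label{t:map}
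Let $\Sigma$ be a surface and $\varkappa$ a $C^\infty$ symplectomorphism between open subsets of $T^*\Sigma$. Let $\K$ be a compact, locally maximal, totally disconnected hyperbolic set of $\varkappa$. Then there exist a neighborhood $\mathcal U$ of $\K$ and $\beta,C_0>0$ with the following property. If $M$ is a compactly microlocalized semiclassical Fourier integral operator associated to $\varkappa$, with wavefront set in $\mathcal U\times\mathcal U$ and $\|M\|_{L^2\to L^2}\le1$, then
$$
\|M^n\|_{L^2\to L^2}=O(h^\beta)\quad\text{for }n\ge C_0\lh.
$$
\end{theo}

The exponents $\beta,\gamma$ are not explicit. The proof uses that the unstable spaces have dimension two, and it leaves open the case of obstacles in $\R^n$, $n\ge4$.

\subsection{Outline of the proof}

The starting idea is that of \cite{DJ}. We cut a product of logarithmic length in the middle. One half produces states on unstable leaves, the other half produces states on stable leaves, and in suitable coordinates their pairing is governed by a fractal uncertainty principle. Two difficulties arise here.

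First, the trace of $\K$ on an unstable leaf may look like a union of long thin tubes. Our uncertainty principle, Proposition~\ref{l:fup}, is therefore an alternative. It gains a power of $h$ everywhere except at points which lie on a straight tube of almost the full length of the chart.

Second, we need coordinates in which nearby unstable leaves are parallel. These always exist on balls of radius slightly above $h^{1/2}$. Proposition~\ref{l:flat} shows that they persist as such a ball is stretched into a tube, provided that the aspect ratio of the tube stays below $h^{-1/2+c_1}$.

We alternate the two propositions. The part of the state which survives the uncertainty principle lives on tubes. We propagate it for a short logarithmic time and use the stretched tubes as the next charts, shortening them when the aspect ratio requires it. An elementary argument (Lemma~\ref{l:terminal}) shows that after a bounded number of steps either the tube or its dual in momentum has nearly macroscopic length. Since $\K$ is totally disconnected, nothing survives at that point.

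Several tools are adapted from elsewhere. The iteration with band-limited weights in \S\ref{s:iteration} goes back to \cite{BD}. Lemma~\ref{l:holmgren} follows the proof of Holmgren's theorem through Kashiwara's watermelon theorem \cite{Sj}, and we combine it with an argument of Bony \cite{Bo}. The polynomial models in \S\ref{s:exit} are in the spirit of Sternberg \cite{St}. Lemma~\ref{l:limit}(2) is a local analog of a property of limits of plane polynomial automorphisms \cite{Fu}. The counting in Lemma~\ref{l:path} uses ideas of Yomdin \cite{Yo} and Pliss \cite{Pl}.

\section{Preliminaries}

Throughout, $h$ is small. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are independent of $h$ and of the points, leaves and times involved. We write $B(r)$ for the ball of radius $r$ in $\R^2$ and $\B$ for the open unit ball of $\mathbb C^2$. For semiclassical notation see \cite{Zw12}.

\subsection{Hyperbolic dynamics}

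Cover $\K$ by finitely many disjoint small open sets. On each of them take local coordinates followed by an affine symplectic map, which is quantized by a unitary operator. In this way we may assume that $\Sigma=\R^2$ and that the unstable and stable spaces are close to $\{d\xi=0\}$ and $\{dx=0\}$. This changes $\|M\|$ by $O(h)$, which is harmless.

A \emph{leaf} is a graph $\{\xi=\nabla\varphi(x)\}$ near $\K$, over a ball of fixed radius, where $\varphi$ has small Hessian and bounded derivatives. Local unstable manifolds of points of $\K$ are called \emph{unstable leaves}. Their union is $\Gamma_+$, the union of the local stable manifolds is $\Gamma_-$, and $\Gamma_+\cap\Gamma_-=\K$. After replacing $\varkappa$ and $M$ by a power, we have the following standard facts; see \cite[\S\S6.2, 6.4, 19.1]{KH} and \cite[Proposition~5.1]{NZ}.
\begin{itemize}
\item[(D1)] Along an orbit staying near $\K$, the images of a leaf contain leaves, with uniform bounds. In the coordinate $x$, the map $\varkappa$ acts between consecutive leaves by maps $F_k$ with bounded derivatives, and the singular values of $DF_k$ lie in $[4,\Lambda/2]$ for a constant $\Lambda$. Compositions of the inverse maps have bounded derivatives. The same holds for $\varkappa^{-1}$ and the images of a fiber $\{x=\mathrm{const}\}$, in the coordinate $\xi$.
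\item[(D2)] There is $\alpha_0\in(0,1)$ such that unstable leaves passing within distance $r$ of each other are $O(r^{\alpha_0})$ close in every $C^k$ norm.
\item[(D3)] If the orbit of $\rho$ stays near $\K$ for $T$ steps and a leaf passes within $r$ of $\rho$, then the leaf contains a point whose orbit stays within $O(r)$ of that of $\rho$ for $T$ steps.
\end{itemize}

For invertible $2\times2$ matrices $L_k$ we always write
\begin{equation}\label{e:pq}
p_k=|L_ke_1|,\qquad q_k=|\det L_k|/p_k.
\end{equation}

\begin{lemm}\label{l:shear}
Let $L_{k+1}=A_kL_k$ with $\|A_k^{\pm1}\|\lesssim1$. Then $L_ke_2$ is the sum of $\alpha_kL_ke_1$ and a vector of length $q_k$ orthogonal to $L_ke_1$, where $|\alpha_{k+1}-\alpha_k|\lesssim q_k/p_k$. Moreover
$$
\|A_{k-1}\cdots A_i\|\lesssim\sum_{j=i}^k\frac{p_k}{p_j}\,\frac{q_j}{q_i}.
$$
\end{lemm}
\begin{proof}
For the first claim, apply $A_k$ to the orthogonal part. It follows that the image at time $k$ of the unit normal at time $i$ has components of length $|\alpha_k-\alpha_i|p_k/q_i$ and $q_k/q_i$. This gives the second claim.
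\end{proof}

If $A_k=DF_k$, then both $p_k$ and $q_k$ grow by a factor in $[4,\Lambda/2]$ at each step.

\subsection{Lagrangian states}

A \emph{superposition} of functions from some family is an integral of such functions against a measure of total variation $O(h^{-C})$, plus $O(h^\infty)_{L^2}$.

Let $\varkappa$ map the leaf of $\varphi$ to the leaf of $\varphi^+$ by the map $F$. If $\partial^\alpha a=O(h^{-s|\alpha|})$ with $s<1/2$, then stationary phase gives
\begin{equation}\label{e:wkb}
M(ae^{i\varphi/h})\sim e^{i\varphi^+/h}\sum_{k\ge0}h^k(\mathcal D_ka)\circ F^{-1},
\end{equation}
where $\mathcal D_k$ is a differential operator of order $2k$ with coefficients bounded in $C^\infty$. This expansion can be iterated $n=O(\lh)$ times with an $O(h^\infty)$ remainder. For $s=0$, the $C^k$ norm of the resulting amplitude is $O(C^nn^{C_k})$ with $C$ independent of $k$; see \cite[Proposition~4.1]{NZ}.

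\begin{lemm}\label{l:states}
There exists $n_0\asymp\lh$ such that the following holds when $n_0\le n\lesssim\lh$ and $\|f\|\le1$. The function $M^nf$ is a superposition of states $ae^{i\varphi/h}$, where $\varphi$ defines an unstable leaf and $a$ is bounded in $C_0^\infty$. The function $(M^*)^nf$ is microlocalized, modulo $O(h^\infty)$, within $h^s$ of $\Gamma_-$ for each $s<1/2$.
\end{lemm}
\begin{proof}
Expand $f$ in plane waves and iterate \eqref{e:wkb}, inserting a fixed partition of unity at each step. This gives a superposition of states on leaves whose past stays in $\mathcal U$ for $n$ steps. By shadowing, each such leaf is exponentially close to an unstable leaf. For large $n_0/\lh$ the phases differ by a constant plus $O(h^2)$, hence by interpolation by a constant plus $O(h)$ in every $C^k$. We absorb the difference in the amplitude. In the same way $(M^*)^nf$ is a superposition of Lagrangian states on stable manifolds, which gives the second statement.
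\end{proof}

\subsection{Exit maps and tubes}\label{s:exit}

Take a leaf, and let $X$ be the set of $x$ for which the point of the leaf above $x$ lies in $\Gamma_-$. Everything below applies equally to a fiber, with $\Gamma_+$ and $\varkappa^{-1}$ in place of $\Gamma_-$ and $\varkappa$.

For $x\in X$ let $\Psi_T=F_{T-1}\circ\dots\circ F_0$ be the composition along the orbit of $x$. Fix $r_0$ with $2^{r_0}\ge8\Lambda$. Replace each $F_k$ by its Taylor polynomial of degree $r_0$ at $\Psi_k(x)$, and move the points $\Psi_k(x)$ to the origin. The resulting composition $\widetilde\Psi_T$ is the \emph{model at $x$}. On a small complex ball each Taylor polynomial multiplies distances by a factor in $[2,\Lambda]$. Fix $\delta_0>0$ much smaller than the radius of this ball.

For a real matrix $D$ with $0<\|D\|\le\delta_0$, the \emph{exit time} $\tau(x,D)$ is the largest $T$ such that $|\widetilde\Psi_k|\le\delta_0$ on $D\B$ for all $k\le T$. The \emph{exit map} is
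$$
\Phi_{x,D}(w)=\delta_0^{-1}\widetilde\Psi_{\tau(x,D)}(Dw),\qquad\Phi_{x,D}:\B\to\B.
$$

\begin{lemm}\label{l:exit}
(1) If $\|A\|\le1$ and $\mathfrak m=\sup_{A\B}|\Phi_{x,D}|>0$, then
$$
\log_\Lambda(1/\mathfrak m)-1\le\tau(x,DA)-\tau(x,D)\le\log_2(1/\mathfrak m).
$$
(2) For $T\le\tau(x,D)$ and real $y,y'\in D\B$, the distances $|\Psi_T(x+y)-\Psi_T(x+y')|$ and $|\widetilde\Psi_T(y)-\widetilde\Psi_T(y')|$ agree up to a factor of $2$.

\noindent(3) If $x,x'\in X$ and $x'+D'\B\subset x+D\B$, then $\tau(x',D')\ge\tau(x,D)-2$.

\noindent(4) There are $c,C>0$ such that $\tau(x,h^sD)-\tau(x,D)\le Cs^c\lh+C$ when $\|D\|\ge h^2$ and $0<s\le1$.
\end{lemm}
\begin{proof}
(1) This follows from the expansion bounds.

(2) In centered coordinates put $H_k=\widetilde\Psi_k\circ\Psi_k^{-1}$ on $B(2\delta_0)$. We claim that $|H_k(y)-y|\le|y|^{r_0+1/2}$ and $\|DH_k(y)-I\|\le|y|^{r_0-1/2}$. Passing from $k$ to $k+1$ multiplies these bounds by at most $\Lambda4^{1/2-r_0}\le1/2$ and adds $O(|y|^{r_0+1})$ and $O(|y|^{r_0})$ respectively. The claim follows by induction, and it implies (2).

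(3) Put $r_k=\delta_02^{k-\tau(x,D)}$. By (2) the two orbits are within $2r_k$ at time $k$, so the two Taylor polynomials differ by $O(r_k^{r_0+1})$ on the relevant complex ball. Since $2^{r_0}>\Lambda$, the two model orbits of a point of $x'+D'\B$ differ by $O(r_k^{r_0+1})$. So the model at $x'$ is bounded by $4r_k$ at time $k$.

(4) Rescale $D$ to have norm $\delta_0$ and put $T(u)=\tau(x,e^{-u}D)$. Let $0\le v\le u$ and $n=T(u-v)$. The function $f(u')=\log\sup_{e^{-u'}D\B}|\widetilde\Psi_n/\delta_0|$ is nonpositive for $u'\ge u-v$, and convex by the three circles theorem. Hence $-f(u+v)\le-2f(u)$. By (1),
$$
T(u+v)-T(u-v)\le C\big(T(u)-T(u-v)+1\big).
$$
Thus $I(v)=T(u_0)-T(u_0-v)$ satisfies $I(v)\le(1-C^{-1})I(2v)+1$ for $2v\le u_0$. Iterating, and using $T(u_0)\lesssim u_0$, we get $I(v)\lesssim(v/u_0)^cu_0+1$. Apply this with $v=s\lh$ and $u_0\lesssim\lh$.
\end{proof}

Consider a sequence of leaves, points $x$, and invertible matrices $D\to0$. Along a subsequence, $\Phi_{x,D}$ converges locally uniformly to some $\Phi$, and $D^{-1}(X-x)\cap\B$ converges to a relatively closed set $S\subset\B$. We call $(\Phi,S)$ a \emph{limit pair}. A limit of limit pairs is a limit pair.

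\begin{lemm}\label{l:limit}
(1) If $(\Phi,S)$ is a limit pair, then $\Phi$ is constant on each connected subset of $S$.

\noindent(2) Let $\Phi\not\equiv0$ be a limit of exit maps with invertible $D$. If $\Phi$ vanishes on the line $\{w_2=0\}$, in some linear coordinates, then $\Phi=w_2^k\Phi_1$ with $\Phi_1$ holomorphic and $\Phi_1(0)\ne0$. In particular, $\Phi$ vanishes on at most one line through $0$.
\end{lemm}
\begin{proof}
(1) Send a real $w$ to the image under $\varkappa^{\tau(x,D)}$ of the point above $x+Dw$. By Lemma~\ref{l:exit}(2), a subsequence of these maps converges to a continuous map with the same real level sets as $\Phi$. Since $\tau(x,D)\to\infty$, the limit sends $S$ into $\K$, which is totally disconnected.

(2) Take $k$ maximal and suppose that $\Phi_1(0)=0$. Some component of $\Phi$ is then $g=w_2^kg_1$, where $g_1(w_1,0)$ has a zero of finite order $a\ge1$ at $0$. Fix a small $r>0$ and then a small $t\ne0$. For $|w_1|=r$, the equation $g=t$ has exactly $k$ small roots $w_2$, all simple and nonzero. The same holds for the corresponding component $g'$ of an exit map $\Phi'$ close to $\Phi$. Following one root we obtain a simple closed curve in $\{g'=t\}$ along which $w_1$ has positive winding number. On this curve $w_2^kg_1$ is close to $t$. Hence $k\,\mathrm{wind}(w_2)+a\,\mathrm{wind}(w_1)=0$, and $w_2$ has negative winding number.

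The inverse branches of the model give a holomorphic left inverse $Z$ of $\Phi'$, defined on all of $\B$. The image of our curve under $\Phi'$ is a Jordan curve in the disc cut out of $\B$ by a complex line. By the argument principle, the two components of $Z$ cannot have winding numbers of opposite signs along it. This is a contradiction.
\end{proof}

We use the same notation in any affine coordinate $z$ on the leaf.

\begin{defi}\label{d:tube}
A \emph{tube} with center $z\in X$, unit direction $V$, length $l$, width $t$ and time $T$ is the rectangle of points $z+s_1lV+s_2tV^\perp$, $s\in[-1,1]^2$, provided that:
\begin{itemize}
\item the orbits of these points stay within $2\delta_0$ of that of $z$ up to time $T$;
\item $\Psi_T$ is Lipschitz in $s$, uniformly in $h$;
\item for each fixed $s_0>0$, the oscillation of $\Psi_T$ on $\{s_1=0,\ |s_2|\le s_0\}$ is bounded below, uniformly in $h$.
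\end{itemize}
\end{defi}

\begin{lemm}\label{l:cross}
Suppose that two tubes have lengths at least $l$ and widths at most $t$, and that some point has $s=o(1)$ in both. Then the angle between their directions is $O(t/l)$.
\end{lemm}
\begin{proof}
Let the times be $T\le T'$, and suppose that the angle divided by $t/l$ tends to infinity. Through the common point draw the segment which is parallel to the second tube and crosses the middle half of the first. Its length is $o(l)$. So $\Psi_{T'}$, and therefore $\Psi_T$, has oscillation $o(1)$ on it. By the Lipschitz bound, $\Psi_T$ has oscillation $o(1)$ on the middle half of the short axis of the first tube, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{t:gap} and \ref{t:map}}

This section reduces both theorems to three statements. Propositions~\ref{l:flat} and~\ref{l:split} are proved in \S\ref{s:windows}, and Proposition~\ref{l:fup} is proved in \S\ref{s:fup}.

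\subsection{Windows and histories}

Put $c_0=\log2/(3\log\Lambda)$. Fix $c_1>0$ small depending on $\Lambda$, put $c_2=\alpha_0c_1/4$, and fix $\varepsilon\ll c_2$. Define
$$
N=h^{-\varepsilon},\qquad\theta=h^{1/2}N^2,\qquad\Delta=\lfloor c_3\varepsilon\lh\rfloor,\qquad m_*=\lceil3\lh/\Delta\rceil,\qquad K=h^{-\varepsilon_1}.
$$
Here $c_3>0$ is so small that each factor $e^{C\Delta}$ met below, with $C$ depending only on $\varkappa$, is at most $N^{1/20}$. The number $m_*$ is bounded. We choose $\varepsilon_1>0$ last, so small that in particular $K^{20m_*}\le2^\Delta$.

Let $\rho$ lie on an unstable leaf with phase $\varphi$, let $L$ be an invertible matrix, and let $n\ge0$. Let $x_k$ be the position of $\varkappa^{k-n}(\rho)$, $0\le k\le n$, and let $F_k$ be the maps between the unstable leaves through these points. Define $L_k$ by $L_n=L$ and $L_{k+1}=DF_k(x_k)L_k$, and recall \eqref{e:pq}.

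\begin{defi}
The triple $(\rho,L,n)$ is a \emph{window} if
\begin{equation}\label{e:window}
\|L\|\lesssim p_n,\quad q_n\asymp\theta,\quad h^{1/2}\lesssim p_0\lesssim\theta,\quad
\max_k\frac{p_k}{q_k}\lesssim h^{-1/2+c_1},\quad\sum_k\frac{q_k}{p_k}\lesssim1.
\end{equation}
Put $G_k(z)=F_{k-1}\circ\dots\circ F_0(x_0+L_0z)$. The \emph{chart} $z$ of the window is defined by $x=G_n(z)$. The \emph{parameter} of a leaf with phase $\varphi'$ is $\sigma=h^{-1}L^T\nabla(\varphi'-\varphi)(x_n)$.
\end{defi}

By Lemma~\ref{l:shear}, $\|L_k\|\lesssim p_k$ for all $k$.

A \emph{history} of length $m\le m_*$ is a list of integers $a_i,b_i\in[\Delta\log2,\Delta\log\Lambda]$, $1\le i\le m$. It records the logarithmic growth along and across a tube during $m$ periods of $\Delta$ steps. Put
$$
A(i,j)=\sum_{i<r\le j}a_r,\qquad B(i,j)=\sum_{i<r\le j}b_r,\qquad Q(k,m)=\max_{k\le i\le m}\big(A(k,i)+B(i,m)\big).
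$$
Let $k_0=0$, and let $k_{m+1}$ be the least $k\in[0,m]$ with $Q(k,m)\le(\frac12-2c_1)\lh$. Define
$$
\ell_m=\theta\,e^{A(k_m,m)}K^{-7(m-k_m)}.
$$
Raising $m$ by one raises $Q$ by at most $\Delta\log\Lambda$, and raising $k$ by one lowers it by at least $\Delta\log2$. Hence $0\le k_{m+1}-k_m\le1+\log_2\Lambda$, and
\begin{equation}\label{e:r}
r_m:=e^{-a_{m+1}}\ell_{m+1}/\ell_m\in[N^{-1/10},K^{-7}].
\end{equation}
Note that $r_m$ does not depend on $a_{m+1},b_{m+1}$.

\begin{defi}\label{d:good}
A \emph{good window} for a history of length $m$ is a triple $(\rho,L,n)$ with $\rho\in\K$, $n=(m-k_m)\Delta$, and $L$ having orthogonal columns of lengths $\ell_m$ and $\theta$, such that:
\begin{enumerate}
\item $p_k\asymp\ell_me^{-A(i,m)}$ and $q_k\asymp\theta e^{-B(i,m)}$ for $k=(i-k_m)\Delta$, $k_m\le i\le m$;
\item if $m\ge1$, then in the chart $z$ there is a tube with center $0$, direction $e_1$, length $K^4$ and width in $[K,K^3]$.
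\end{enumerate}
An \emph{atom} of a good window is a function $a(z)e^{i\varphi'/h}$, where $a$ is bounded in $C_0^\infty(\R^2)$ and $\varphi'$ defines an unstable leaf with parameter $|\sigma|\lesssim N^2$. A \emph{state} for a history is a superposition of atoms of its good windows. All constants here may depend on $m$.
\end{defi}

Condition (1) implies \eqref{e:window}, since it gives $p_0\asymp\theta K^{-7(m-k_m)}$ and
\begin{equation}\label{e:aspect}
2^{n/2}\lesssim p_k/q_k\lesssim e^{Q(k_m,m)}\Lambda^\Delta\le h^{-1/2+2c_1}N.
\end{equation}
We call a history \emph{terminal} if $A(k_m,m)$ or $B(k_m,m)$ is at least $(\frac12-3c_1)\lh$.

\begin{lemm}\label{l:terminal}
Every history of length $m_*$ has a terminal initial segment.
\end{lemm}
\begin{proof}
Let $i\in[0,m_*-1]$ maximize $A(0,i)-B(0,i)$. Then $Q(i,m)=B(i,m)$ for $i\le m<m_*$, and $Q(k,i)=A(k,i)$ for $k\le i$. Let $\mathcal I$ be the interval from $(\frac12-3c_1)\lh$ to $(\frac12-2c_1)\lh$. If $i\le m_*/2$, then $B(i,m)\in\mathcal I$ for some $m<m_*$. So $k_{m+1}\le i$, and the segment of length $m+1$ is terminal. Otherwise $A(k,i)\in\mathcal I$ for some $k$. So $k_{i+1}\le k$, and the segment of length $i+1$ is terminal.
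\end{proof}

\subsection{Key estimates}

The first statement says that unstable leaves are parallel in the chart of a window. Remainders which are functions of $z$ are estimated together with all their derivatives.

\begin{prop}\label{l:flat}
The following holds for every window, when $|z|,|\sigma|\le N^9$.
\begin{enumerate}
\item $DG_k(z)=L_k+O(h^{c_2}p_k)$ and $\det DG_k(z)=(1+O(h^{c_2}))\det L_k$.
\item The map $w\mapsto G_k^{-1}(x_k+\theta w)$, $|w|\le N^9$, is linear up to $O(h^{c_2})$.
\item Let $\varphi'$ define an unstable leaf with parameter $\sigma$, and let $\rho'$ be its point above $x_n$. Then
$$
h^{-1}(\varphi'-\varphi)(G_n(z))=\mathrm{const}+\sigma\cdot z+O(h^{c_2}).
$$
Moreover $(\rho',L,n)$ is a window, with comparable $p_k,q_k$ and with chart $z+O(h^{c_2})$.
\item If $L$ has orthogonal columns, then $\Theta(\sigma)=\varkappa^{-n}(\rho+(0,hL^{-T}\sigma))$ satisfies $|\partial_2\Theta|\asymp h/q_0$ and $|\partial_1\Theta|\lesssim(h/q_0)\sum_kq_k/p_k$.
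\end{enumerate}
\end{prop}

By (1), a window may be recentered at any point with bounded $z$. The second statement splits a state among windows.

\begin{prop}\label{l:split}
Each state can be written as $u=\sum_ju_j+O(h^\infty)$, where $u_j$ is a superposition of atoms of a single good window and $\sum\|u_j\|^2\lesssim\|u\|^2+O(h^\infty)$. If $\psi_j$ satisfies $|\partial_z^\alpha\psi_j|\lesssim N^{|\alpha|}$ in the chart of the $j$th window, then
$$
\Big\|\sum_j\psi_ju_j\Big\|^2\lesssim\sum_j\|\psi_ju_j\|^2+O(h^\infty).
$$
\end{prop}

The third statement is the uncertainty principle. For a window and a constant $C_1$ put
$$
X=\{z\in B(C_1):(G_n(z),\nabla\varphi(G_n(z)))\in\K\},\qquad
Y=\{\sigma\in B(C_1N^2):\rho+(0,hL^{-T}\sigma)\in\Gamma_+\}.
$$
Here $z$ is an affine coordinate on the leaf through $\varkappa^{-n}(\rho)$, and $\sigma$ is an affine coordinate on a fiber. So \S\ref{s:exit} applies to both sets.

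\begin{prop}\label{l:fup}
Let $\mathcal C$ be either the unit circle or $\{\pm e_2\}$. In the second case assume that each limit as $h\to0$ of exit maps $\Phi_{\sigma,D}$, with $\sigma\in Y$ and $D$ diagonal with entries in $[1,N^2]$, vanishes on $\R e_1$. Then there exist $\beta>0$, independent of the window, and $X_0\subset X$ such that:
\begin{enumerate}
\item for $z\in X\setminus X_0$ and $t\in[N^{-1/2},K^{-10}]$ there is a tube with center $z$, direction $V\in\mathcal C$, length $K^{-2}$, width in $[t,Kt]$, and time at most $\tau(z,K^{-2}VV^T)$;
\item $\|f\|_{L^2(X_0+B(C_1/N))}\lesssim h^\beta\|f\|_{L^2}$ whenever $\supp\hat f\subset Y+B(K)$.
\end{enumerate}
\end{prop}

\subsection{One period of propagation}

Fix $g$ with $\|g\|\le1$ and put $v_m=(M^*)^{n_0+(m_*-m)\Delta}g$.

\begin{lemm}\label{l:step}
Let $u$ be a state with $\|u\|\lesssim1$ for a history of length $m$. If the history is terminal, then $\langle u,v_m\rangle=O(h^\beta)$. If it is not and $m<m_*$, then
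$$
\langle u,v_m\rangle=\sum_{a,b}\langle u_{a,b},v_{m+1}\rangle+O(h^\beta),
$$
where $u_{a,b}$ is a state for the history extended by $(a,b)$, and $\|u_{a,b}\|\lesssim1$.
\end{lemm}
\begin{proof}
1. Split $u$ by Proposition~\ref{l:split} and work in the chart of one $u_j$, with $C_1$ large. By Proposition~\ref{l:flat}(3), the Fourier transform in $z$ of $e^{-i\varphi/h}u_j$ is $O(h^\infty)$ outside $Y+B(K)$. The Jacobian of the chart is almost constant. So Proposition~\ref{l:fup}(2) applies to $u_j$.

Take a cutoff $\chi_X$, smooth at scale $1/N$, supported in $X+B(C_1/N)$ and equal to $1$ on $X+B(C_1/2N)$. The leaves of the atoms pass within $O(h^{1/2})$ of the leaf of $\varphi$. Hence $(1-\chi_X)u_j$ is microlocalized at distance $\gtrsim h^{1/2}N$ from $\Gamma_-$, and by Lemma~\ref{l:states} it is orthogonal to $v_m$ modulo $O(h^\infty)$. This remains true after multiplication by a function smooth at scale $1/N$. Therefore, if $\psi_j$ is smooth at scale $1/N$ and equals $1$ on $(X\setminus X_0)+B(C_1/N)$, Proposition~\ref{l:split} gives
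\begin{equation}\label{e:keep}
\langle u,v_m\rangle=\Big\langle M^\Delta\sum_j\psi_ju_j,v_{m+1}\Big\rangle+O(h^\beta).
\end{equation}

2. Let $m\ge1$. We claim that a tube from Proposition~\ref{l:fup}(1) of width at most $K^32^{-\Delta}$ has $|V_2|\le|V_1|$. Let $T'$ be its time, and let $T$ be the time of the tube in Definition~\ref{d:good}(2). Since $\Psi_T$ is Lipschitz in $z$, we have $T'\ge T+\log_\Lambda(2^\Delta K^{-3})-C$. If $|V_2|>|V_1|$, then a segment of length $O(K^3)$ through $z$ in the direction $V$ crosses the tube of the window, so $\tau(z,K^4VV^T)\le T+C$. Lemma~\ref{l:exit}(4) then gives $T'\le T+C\varepsilon_1^c\lh+C$. For small $\varepsilon_1$ this is a contradiction.

3. Suppose that the history is terminal. For the tube of a good window we have $\Lambda^{T-n}K^3\theta\gtrsim1$ and $2^{T-n}\ell_m\lesssim1$, so $\ell_m\le h^{c_0}$. If $A(k_m,m)\ge(\frac12-3c_1)\lh$, then $\ell_m\ge h^{4c_1}$. So there are no good windows and $u=O(h^\infty)$.

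If instead $B(k_m,m)\ge(\frac12-3c_1)\lh$, then $h/q_0\ge h^{4c_1}$ and $2^n\ge h^{-c_0}$. By \eqref{e:aspect} and Proposition~\ref{l:flat}(4), $|\partial_2\Theta|\gtrsim h^{4c_1}$ and $|\partial_1\Theta|\le h^{c_0/3}$. For diagonal $D$ with entries in $[1,N^2]$ this gives $\tau(\sigma,D)\le n+8c_1\lh$. Hence $|\Phi_{\sigma,D}|\lesssim\Lambda^{8c_1\lh}N^2h^{c_0/3}=o(1)$ on $\R e_1\cap\B$, as $c_1$ is small. We may thus take $\mathcal C=\{\pm e_2\}$. By step 2, $X_0=X$, and step 1 with $\psi_j=0$ gives $\langle u,v_m\rangle=O(h^\beta)$.

4. In the nonterminal case let $\mathcal C$ be the circle. For $z\in X$ and a direction $V$, with $|V_2|\le|V_1|$ if $m\ge1$, let $e^{a(z,V)}$ be the growth of the vector $DG_n(z)V$ during the next $\Delta$ steps. Define $b(z,V)$ so that $e^{a+b}$ is the growth of area. These numbers change by $o(1)$ if $z$ moves by a bounded amount and $V$ turns by at most $K^5e^{-b}$. Indeed, moving $z$ changes the orbit and the direction of the vector by $O(h^{c_2})$. By Lemma~\ref{l:shear}, turning $V$ changes the growth by a relative amount $O(K^5\Delta2^{-\Delta})$.

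Let $z\in X\setminus X_0$. Take a tube at $z$ with $t=N^{-1/2}$, and let $a,b$ be the integer parts of the two numbers for its direction. Then take a tube at $z$ with $t=K^{3/2}e^{-b}$, and call its direction $V_z$. By Lemma~\ref{l:cross} the two directions differ by at most $K^5e^{-b}$. So $a(z,V_z)=a+O(1)$ and $b(z,V_z)=b+O(1)$.

Extend the history by $(a,b)$. Apply $\varkappa^\Delta$ to the point of the leaf above $G_n(z)$ and to the direction of $DG_n(z)V_z$. These data define a triple as in Definition~\ref{d:good}, and we check that it is a good window. If $m\ge1$, then \eqref{e:aspect} and Lemma~\ref{l:shear} give $|L_ke_2|=o(p_k)$. So $|DG_k(z)V_z|\asymp p_k$ by step 2 and Proposition~\ref{l:flat}(1). This gives condition (1).

Let $z^+$ be the new chart, pulled back by $\Delta$ steps along the leaf of $\varphi$. Since $k_m\le k_{m+1}\le m$, Proposition~\ref{l:flat}(2) shows that $z$ is an affine function of $z^+$ up to $O(h^{c_2})$. By \eqref{e:r} and Lemma~\ref{l:shear}, the unit square in $z^+$ corresponds, up to bounded factors, to the parallelogram $\mathcal R_z$ centered at $z$ with sides $r_mV_z$ and $e^{-b}e_2$. (For $m=0$ the second side is $e^{-b}V_z^\perp$.) The second tube is at least $K^5$ times longer than $\mathcal R_z$, and between $K^{3/2}$ and $K^{5/2}$ times wider. This gives condition (2).

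5. Suppose that bounded dilates of $\mathcal R_z$ and $\mathcal R_{z'}$ meet, and that $b\le b'$. By Lemma~\ref{l:cross}, the directions $V_z,V_{z'}$ differ by at most $K^5e^{-b}$. So $b'=b+O(1)$, and the two parallelograms are comparable. A slowly varying family of this kind admits an adapted partition of unity \cite[Theorem~1.4.10]{Ho}. We take for $\psi_j$ in \eqref{e:keep} a sum of boundedly overlapping functions, each attached to a point of $X\setminus X_0$ and bounded in $C_0^\infty$ in its chart $z^+$. Let $\psi_{j,a,b}$ be the sum of the terms with given $(a,b)$, and put
$$
u_{a,b}=M^\Delta\sum_j\psi_{j,a,b}u_j.
$$
Proposition~\ref{l:split} gives $\|u_{a,b}\|\lesssim1$.

It remains to check that $M^\Delta$ maps one term of the partition times an atom $a(z)e^{i\varphi'/h}$ to an $O(h^{-C})$ multiple of an atom of the new window. As a function of $z^+$, the difference $\nabla\varphi'-\nabla\varphi$ is $O(h^{1/2})$ with all derivatives. So the $\Delta$-step maps along the two leaves differ by $O(h^{1/2}N)$, which is $O(N^{-1})$ in the new chart. The difference of the phases is transported up to a constant and an error $O(hN)$, so the new leaf has parameter $O(N^2)$. Finally, in the transported chart each operator $h\partial_x^2$ in \eqref{e:wkb} has coefficients $O(N^{-3})$ with all derivatives. Iterating \eqref{e:wkb} thus gives an amplitude which, after division by $C^\Delta$, is bounded in $C_0^\infty$ in the new chart.
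\end{proof}

\subsection{End of the proof of Theorem~\ref{t:map}}

Let $\|f\|\le1$. Take a symbol $\chi$, smooth at scale $\theta$, equal to $1$ within $\theta$ of $\Gamma_-$ and supported within $2\theta$ of it. By Lemma~\ref{l:states}, $u=\Op_h(\chi)M^{n_0}f$ satisfies $\langle M^{n_0}f,v_0\rangle=\langle u,v_0\rangle+O(h^\infty)$. A partition of unity at scale $\theta$ shows that $u$ is a state for the empty history.

Apply Lemma~\ref{l:step} repeatedly. By Lemma~\ref{l:terminal} every branch ends after at most $m_*$ steps, and there are $O(\lh^{2m_*})$ branches. Therefore
$$
|\langle M^{2n_0+m_*\Delta}f,g\rangle|\lesssim\lh^{2m_*}h^\beta.
$$
Since $\|M\|\le1$, this proves Theorem~\ref{t:map} with any smaller $\beta$. \qed

\subsection{Proof of Theorem~\ref{t:gap}}

We may assume $J\ge2$, as one obstacle is nontrapping. Let $\Sigma=\partial\Omega$ and let $\varkappa$ be the billiard map on the coball bundle of $\Sigma$. By the no-eclipse condition its trapped set $\K$ contains no glancing points. It is a locally maximal hyperbolic set, coded by the sequence of obstacles visited, and so it is totally disconnected \cite{Ik88,NSZ}.

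Suppose that the theorem fails for a given $\gamma$. By the symmetry $\lambda\mapsto-\bar\lambda$, there is a sequence $\lambda$ with $h=1/\Re\lambda\to0^+$ and $-\gamma\le\Im\lambda\le1$, and there are outgoing Dirichlet solutions of $(-\Delta_\Omega-\lambda^2)u=O(h^\infty)_{L^2}$. The right-hand sides are supported in a fixed ball, and $u$ has norm $1$ on a larger ball. We use two standard facts; see \cite{MS}, the appendices of \cite{Ge}, and \cite[\S6]{NSZ}.
\begin{itemize}
\item The set $\WF_h(u)$, taken up to the boundary, is nonempty, closed, and invariant under the generalized billiard flow. It contains no ray coming in from infinity.
\item Near $\K$ put $v=\Op_h((1-|\xi|^2)^{-1/4})h\partial_\nu u$. Then $\WF_h(v)$ consists of the reflection points of the rays in $\WF_h(u)$. Microlocally $v=M_0v$, where $M_0$ is a Fourier integral operator associated to $\varkappa$. Its principal symbol has modulus $e^{-t\Im\lambda}$, where $t$ is the length of the ray between the two reflections.
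\end{itemize}
By the first fact, all rays in $\WF_h(u)$ are trapped in the past. Passing to limit points we get $\WF_h(v)\cap\K\ne\emptyset$.

Let $\Gamma^{(k)}$ be the set of backward trapped points which have at least $k$ transversal reflections in the future. These sets shrink to $\K$, and $\Gamma^{(k+1)}=\varkappa^{-1}(\Gamma^{(k)})$ is relatively compact in $\Gamma^{(k)}$ by the no-eclipse condition. For large $k$ choose $\vartheta\in C_0^\infty(\mathcal U;[0,1])$ equal to $1$ near the closure of $\Gamma^{(k+1)}$, such that all backward trapped points of $\supp\vartheta$ lie in $\Gamma^{(k)}$. Then $w=\Op_h(\vartheta)v$ satisfies
$$
w=Mw+O(h^\infty),\qquad M=\Op_h(\vartheta)M_0\Op_h(\vartheta),\qquad\|M\|\le e^{C\gamma},
$$
where $C$ depends only on the obstacles. By Theorem~\ref{t:map}, $\|M^n\|=O(h^{\beta-CC_0\gamma})$ for $n=\lceil C_0\lh\rceil$. If $\gamma<\beta/(CC_0)$, then $w=O(h^\infty)$. This contradicts $\WF_h(v)\cap\K\ne\emptyset$. \qed

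\section{Analysis in windows}\label{s:windows}

\subsection{A distortion estimate}

The next lemma applies both to leaves and to backward images of fibers.

\begin{lemm}\label{l:dist}
Let $F_k$ be as in (D1), and let $L_{k+1}=DF_k(x_k)L_k$ along an orbit of length $n\lesssim\lh$. Assume that $\|L_k\|\lesssim p_k$, $q_n\lesssim\theta$, and $E_k:=p_k/q_k\lesssim h^{-1/2+c_1}$. Put $u_k=\sum_{i\le j\le k}p_iE_i/E_j$. Then
\begin{equation}\label{e:u}
p_k\le u_k\lesssim\lh^2h^{-1/2+c_1}q_k.
\end{equation}
For $|z|\le N^{10}$, the maps $G_k$ and the matrices $J_k=(DG_k)^{-1}$ satisfy $\|J_k\|\lesssim1/q_k$ and
\begin{equation}\label{e:dist}
\|\partial^\alpha DG_k\|\lesssim u_kp_k,\qquad\big|\partial^\alpha\log|\det DG_k|\big|\lesssim p_k,\qquad\|\partial^\alpha J_k\|\lesssim u_k/q_k\qquad(|\alpha|\ge1).
\end{equation}
\end{lemm}
\begin{proof}
Since $p_k,q_k$ increase, $p_iE_i/E_j\le E_iq_k$. This gives \eqref{e:u}, and so $u_k\le h^{c_1-3\varepsilon}$.

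Argue by induction on $k$. For $i<k$ the inductive hypothesis gives $DG_i(z)=L_i+o(p_i)$. Hence for $i\le k$ the quantities \eqref{e:pq} of the matrices $DG_i(z)$ are comparable to $p_i,q_i$. By the chain rule, $\partial^\alpha DG_k$ is a sum over $i\le k$ of the derivative of $F_{k-1}\circ\dots\circ F_i$ applied to terms of size $O(p_i^2)$. By Lemma~\ref{l:shear} its norm is at most a constant times
$$
\sum_{i\le j\le k}\frac{p_k}{p_j}\,\frac{q_j}{q_i}\,p_i^2=u_kp_k.
$$
Next, $\log|\det DG_k|$ is a constant plus a sum of smooth functions of $G_i$, $i<k$. This gives the second bound. Cramer's rule gives the bounds on $J_k$.
\end{proof}

\subsection{Proof of Proposition~\ref{l:flat}}

Part (1) follows from \eqref{e:dist}. For (2), let $x_i+y_i$, $i\le k$, be the preimages of $x_k+\theta w$. Then $|y_i|\le N^9\theta$ and
$$
L_i^{-1}y_i=L_{i+1}^{-1}y_{i+1}+L_i^{-1}O(|y_{i+1}|^2).
$$
Since $\|L_i^{-1}\|\lesssim1/q_i\lesssim h^{-1+c_1}$, the errors and their derivatives sum to $O(h^{c_2})$.

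Now apply Lemma~\ref{l:dist} to the backward images of the fiber through $\rho$, starting from the matrix $hL^{-T}$ and exchanging the two columns. Since $\varkappa$ is symplectic, the matrix at $\varkappa^{k-n}(\rho)$ equals $hL_k^{-T}$ up to a bounded left factor with bounded inverse. Its quantities \eqref{e:pq} are comparable to $h/q_k$ and $h/p_k$, so the hypotheses hold by \eqref{e:window}. We find that these quantities are the same, up to constants, along the backward orbit of $\rho+(0,hL^{-T}\sigma)$ for every $|\sigma|\le N^{10}$. These orbits stay within $h^{c_1/2}$ of that of $\rho$. Part (4) now follows from Lemma~\ref{l:shear}.

To prove (3), put $\rho_t=\rho+(0,thL^{-T}\sigma)$, $0\le t\le1$. Let $\varphi_0,\varphi_0'$ be the phases of the unstable leaves through $\varkappa^{-n}(\rho)$ and $\varkappa^{-n}(\rho')$. Add a linear function to $(1-t)\varphi_0+t\varphi_0'$ so that its leaf passes through $\varkappa^{-n}(\rho_t)$. Let $\phi_k$ be the phase of the $k$th image of this leaf. From now on $x_k,F_k,L_k,G_k,J_k$ refer to these leaves, with $L_n=L$, and a dot denotes $\partial_t$. By the previous paragraph and symplectic duality, $p_k,q_k$ and $\|L_k\|$ are independent of $t$ up to constants. So Lemma~\ref{l:dist} applies for each $t$.

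Since $\varkappa$ is symplectic, $\dot\phi_k\circ G_k$ is independent of $k$ up to an additive constant. Its gradient at $z=0$ is $h\sigma$. By (D2), the derivatives of $\dot\phi_0$ of order at least two are $O(h^{2c_2})$. Since $G_0$ is affine and $p_0\lesssim\theta$, we get
\begin{equation}\label{e:phase}
h^{-1}\dot\phi_n\circ G_n=\mathrm{const}+\sigma\cdot z+O(h^{3c_2/2}).
\end{equation}

We next compute how the chart depends on $t$. Fix a point at time $n$ and let $y_k$ be its preimages. Differentiate $y_{k+1}=\varkappa_x(y_k,\nabla\phi_k(y_k))$, where $\varkappa_x$ is the position component of $\varkappa$, and use $\dot y_n=0$. With $S_k=(DF_k)^{-1}\partial_\xi\varkappa_x$ this gives
\begin{equation}\label{e:zdot}
\dot z=(\text{an affine function of }z)-\sum_{k<n}J_kS_k(G_k)J_k^T\,L_0^T\nabla\dot\phi_0(G_0).
\end{equation}
Define bounded constant matrices $U_k$, with $U_n=0$, by requiring that
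$$
\widetilde S_k:=S_k+U_k-(DF_k)^{-1}U_{k+1}(DF_k)^{-T}
$$
vanish at $x_k$. Since $J_{k+1}=J_k(DF_k)^{-1}$ and $J_0=L_0^{-1}$, the sum in \eqref{e:zdot} telescopes to
$$
-L_0^{-1}U_0\nabla\dot\phi_0(G_0)+h\sum_kJ_k\widetilde S_k(G_k)J_k^T\sigma+\sum_kJ_k\widetilde S_k(G_k)(L_0J_k)^T\mathbf r(z),
$$
where $\mathbf r=\nabla\dot\phi_0(G_0)-\nabla\dot\phi_0(x_0)=O(N^{10}p_0)$.

We bound the derivatives of order at least two of the three terms, up to bounded powers of $N$. The first gives $p_0^2/q_0\lesssim\theta h^{-1/2+c_1}$. In the third, $L_0J_k$ is the derivative of a composition of inverse maps, so it is bounded with all derivatives. This term gives $p_0p_k/q_k\lesssim\theta h^{-1/2+c_1}$. In the second term, $\widetilde S_k(G_k)$ and its first derivatives are $O(p_k)$, and its higher derivatives are $O(u_kp_k)$. So by \eqref{e:dist} each derivative of order at least two contains a factor $u_k$. By \eqref{e:u} this term gives
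$$
h\,\frac{p_ku_k}{q_k^2}\lesssim h\,\lh^2\,\big(h^{-1/2+c_1}\big)^2=\lh^2h^{2c_1}.
$$
The value and the derivative of the chart at $x_n$ do not depend on $t$, so $\dot z$ vanishes to second order at $z=0$. Therefore $\dot z=O(h^{c_1/2})$ for $|z|\le N^{10}$, with all derivatives. Integrating this bound and \eqref{e:phase} in $t$ proves (3). \qed

\subsection{Proof of Proposition~\ref{l:split}}

Fix the history. A \emph{packet} of a good window is a function $a(z)e^{i\sigma\cdot z}e^{i\varphi/h}$, where $a$ has bounded support, $|\partial^\alpha a|\lesssim N^{|\alpha|}$, and $|\sigma|\lesssim N^2$. By Proposition~\ref{l:flat}(3), atoms are packets. Two good windows are \emph{neighbors} if:
\begin{itemize}
\item on bounded sets their charts differ, up to $O(h^{c_2})$, by a bounded affine map with bounded inverse;
\item the leaf of each has parameter $O(N^2)$ in the other.
\end{itemize}

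\begin{lemm}\label{l:orth}
Packets of two good windows have inner product $O(h^\infty)$ unless the windows are neighbors, with constants depending on those of the packets.
\end{lemm}
\begin{proof}
Let $z,z'$ be the charts and $\omega=\varphi'-\varphi$. The amplitudes, including the factors $e^{i\sigma\cdot z}$, are smooth in $x$ at scale $\theta/N^2=h^{1/2}$. So the region $|\nabla\omega|\ge Kh^{1/2}$ contributes $O(h^\infty)$. We insert a cutoff to $|\nabla\omega|\le2Kh^{1/2}$, given by a smooth function of $\nabla\omega/(Kh^{1/2})$.

Let $x$ lie in the remaining support, and let $V,V'$ be the unit tangent vectors at $x$ to the $z_1$-line and the $z_1'$-line. Put
$$
\ell(x)=\min\big(\ell_m,\ 2KN^2h/|V\cdot\nabla\omega(x)|\big)\ge\theta.
$$
For $\theta\le\ell\le\ell(x)$ take the point of the first leaf above $x$ and the matrix with columns $\ell V,\theta V^\perp$. Go back in time until the first column has length $O(\theta)$. This defines a window, which we call the small window, with chart $\tilde z$. In it the second leaf has parameter $O(KN^2)$. Proposition~\ref{l:flat}(2,3) shows that
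\begin{equation}\label{e:small}
\begin{gathered}
\text{if }\angle(V,V')\lesssim\theta/\ell,\text{ then }z\text{ and }z'\text{ are affine in }\tilde z\text{ up to }O(h^{c_2}),\\
\text{with bounded linear parts, for }|\tilde z|\le N.
\end{gathered}
\end{equation}

We claim that $\angle(V,V')\lesssim\theta/\ell(x)$. This is trivial for $m=0$. If it fails for $m\ge1$, choose $\ell$ with $\angle(V,V')\asymp\theta/\ell$. In the chart $\tilde z$ the tubes of the two good windows then cross at an angle $\asymp1$, and have lengths $\gtrsim K^4$ and widths between $K/C$ and $CK^3$. They lie on different leaves, at distance $O(Kh^{1/2})$ from each other. Let $T$ be the smaller of their times. By (D3) and the Lipschitz bound for the tube with that time, the maps $\Psi_T$ of the two leaves differ by $O(h^{1/2}/\theta)=o(1)$ on the segment used in the proof of Lemma~\ref{l:cross}. That proof then gives a contradiction. So \eqref{e:small} applies with $\ell=\ell(x)$.

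Suppose that $\ell(x)<\ell_m$ for all $x$. On each small window $\omega/h$ is linear up to $O(h^{c_2})$, and its $\tilde z_1$-derivative has size $\asymp KN^2$. It follows that the small windows vary slowly, so they carry a partition of unity. The amplitudes and the cutoff are smooth in $\tilde z$ at scale $N^{-2}$. Each integration by parts in $\tilde z_1$ thus gains $K^{-1}$, and the inner product is $O(h^\infty)$.

If $\ell(x)=\ell_m$ for some $x$, then the charts $z,z'$ are comparable and $\omega/h$ is linear in $z$ up to $O(h^{c_2})$. Either its gradient is $O(N^2)$ and the windows are neighbors, or integration by parts in $z$ gives $O(h^\infty)$.
\end{proof}

Choose a maximal list of good windows such that the center of none of them has $|z|\le1$ and leaf parameter $|\sigma|\le N^2$ in an earlier one. The list has $O(h^{-C})$ members. By the proof of Lemma~\ref{l:orth}, every good window is a neighbor of some member. By a volume count in $(z,\sigma/N^2)$, each good window has boundedly many neighbors in the list. For the $j$th member put
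$$
\Pi_j=e^{i\varphi/h}\chi(z)\chi(D_z/N^2)\chi(z)e^{-i\varphi/h},
$$
where $\chi\in C_0^\infty(\R^2)$ equals $1$ on a large ball. The ranges of $\Pi_j$ and $\Pi_j^*$ consist of superpositions of packets. By Lemma~\ref{l:orth} and the Cotlar--Stein theorem, $\sum\Pi_j^*\Pi_j$ and all partial sums of $\sum\Pi_j$ are bounded.

Apply $\Pi_j$ to an atom and work modulo $O(h^\infty)$. The result is zero unless the windows are neighbors. In that case it is an atom with the same leaf and no larger support, and it is also an atom of the $j$th window. For at least one $j$, the operator $\Pi_j$ fixes all atoms with this leaf and support.

Color the list with finitely many colors so that no good window has two neighbors of the same color. Let $\Pi^{(c)}$ be the sum of the $\Pi_j$ of color $c$. Then $\prod_c(I-\Pi^{(c)})$ annihilates every atom. For $j$ of color $c$ put
$$
u_j=\Pi_j(I-\Pi^{(c-1)})\cdots(I-\Pi^{(1)})u.
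$$
Then $u=\sum u_j+O(h^\infty)$ and $\sum\|u_j\|^2\lesssim\|u\|^2$. Finally, $\psi_ju_j$ is a superposition of packets, so Lemma~\ref{l:orth} gives the last assertion of the proposition. \qed

\section{Fractal uncertainty principle}\label{s:fup}

In this section we prove Proposition~\ref{l:fup}. We fix constants in the following order: a small $\mu$, a large integer $d$, a small $\delta$ with $1/\delta\in\mathbb N$, small $\nu_1,\nu_2,\nu_0,\varrho$, and a small $\eta$. All exit times below are $O(\lh)$.

\subsection{Paths of ellipses}

For $z\in X$ and an invertible matrix $D$, we call the pair $(z,D)$
\begin{itemize}
\item \emph{degenerate}, if $\sup_{\B/2}|\Phi_{z,D}|<\Lambda^{-d-5}$;
\item \emph{flat}, if it is not degenerate and $\sup_{|t|\le1/2}|\Phi_{z,D}(tv)|\le\nu_0$ for some $v\in\mathcal C$, which we fix;
\item \emph{porous}, otherwise.
\end{itemize}
Let $A_v$ multiply $v$ by $1-\delta$ and $v^\perp$ by $\Lambda^{-3}$. The \emph{successor} of the pair is $DA_v$ if it is flat, and $\Lambda^{-3}D$ otherwise.

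\begin{lemm}\label{l:flatstep}
There exists $\nu_1>0$ such that for each $\nu_2>0$ the following holds if $\nu_0,\varrho$ are small. Let $(z',D)$ be flat with direction $v$, let $z\in X\cap(z'+DB(\varrho))$, and put $\Phi=\Phi_{z,D/2}$. Then for some $k\ge1$, bounded in terms of $d$:
\begin{enumerate}
\item $\tau(z,DA_v/2)\ge\tau(z,D/2)+k$;
\item for each unit vector $w$ with $|w\cdot v^\perp|\ge\delta\Lambda^{-3}$, some Taylor coefficient of $t\mapsto\Phi(tw)$ of order at most $k$ has norm at least $\nu_1$;
\item $\sup_{|t|\le1/2}|\Phi(tv)|\le\nu_2$.
\end{enumerate}
\end{lemm}
\begin{proof}
By Lemma~\ref{l:exit}(3), $\tau(z,D/2)\ge\tau(z',D)-2$. Since $(z',D)$ is not degenerate, the oscillation of $\Phi_{z',D}$ on $B(1/4)$ is bounded below in terms of $d$, by Montel's theorem. So Lemma~\ref{l:exit}(2) gives $\tau(z,D/2)\le\tau(z',D)+C_d$, and for real $w$
$$
|\Phi(w)|\asymp|\Phi_{z',D}(w_0+w/2)-\Phi_{z',D}(w_0)|,\qquad w_0=D^{-1}(z-z').
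$$
Consider the compact set of all limits of $(\Phi,v)$ as $\nu_0,\varrho\to0$. Each limit map is nonzero and vanishes on $\R v$. By Lemma~\ref{l:limit}(2) it equals $(w\cdot v^\perp)^k\Phi_1$ with $\Phi_1(0)\ne0$. By the Schwarz lemma it is bounded by $\Lambda^{-3k}$ on $A_v\B$. Nearby pairs therefore satisfy $\sup_{A_v\B}|\Phi|\le\Lambda^{-2k}$, which gives (1) by Lemma~\ref{l:exit}(1). They also satisfy (2) for some $\nu_1$. A finite subcover gives a uniform $\nu_1$. Finally (3) holds for all pairs close enough to the compact set.
\end{proof}

Choose $n_1\asymp\lh$ with $K^{-1}\Lambda^{-3n_1}\asymp N^{-3/4}$. A \emph{path} is a sequence of pairs $(z_j,D_j)$, $0\le j<n_1$, where $D_0=K^{-1}I$, the points $z_j\in X$ are arbitrary, and $D_{j+1}$ is the successor of $(z_j,D_j)$. Step $j$ is \emph{exceptional for $z\in X$} if $(z_j,D_j)$ is porous or $z\notin z_j+D_jB(\varrho)$. Let $X_0$ be the set of $z\in X$ for which every path has more than $20\eta n_1$ exceptional steps.

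\begin{lemm}\label{l:path}
Proposition~\ref{l:fup}(1) holds for this set $X_0$.
\end{lemm}
\begin{proof}
Fix $z\notin X_0$ and a path with at most $20\eta n_1$ exceptional steps. Put $\mathsf k_j=0$ at the exceptional steps. At the other flat steps let $\mathsf k_j$ be the number $k$ of Lemma~\ref{l:flatstep}. At the other degenerate steps put $\mathsf k_j=d$; there $\tau(z,2D_{j+1})\ge\tau(z,2D_j)+d$ by Lemma~\ref{l:exit}(1,3). The sequences $\tau(z,2D_j)$ and $\tau(z,D_j/2)$ are nondecreasing, so $\sum\mathsf k_j\le Cn_1$ with $C$ independent of $d$. Since the harmonic series diverges, there is $r\in[1,d-1]$ with
$$
r\cdot\#\{j:\mathsf k_j>r\}\le Cn_1/\log d.
$$
Call a step \emph{bad} if it is exceptional or $\mathsf k_j>r$. All other steps are flat. By the one-sided maximal inequality, all but $\mu^{-1}(C/\log d+20\eta d)n_1$ indices $j_*$ have the property that bad steps have density at most $\mu/r$ in every interval $[j,j_*]$. For $d$ large and $\eta$ small, we can thus find such an index with
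$$
K^{1/4}t\le K^{-1}\Lambda^{-3j_*}\le K^{1/2}t.
$$
Step $j_*$ is not bad. Let $v$ be its direction, $D=D_{j_*}$, and $w_j=D_j^{-1}Dv$. Write $i=j_*-j$, and let $\mathsf n_j\le2\mu i/r$ be the number of bad steps in $[j,j_*)$. We claim that
\begin{equation}\label{e:ballistic}
|w_j|\ge(1-2\delta)^i\Lambda^{-3\mathsf n_j}.
\end{equation}

We argue by downward induction on $j$. We always have $|w_j|\ge\Lambda^{-3}|w_{j+1}|$, which settles the bad steps. Suppose that step $j$ is not bad and has direction $v_j$. By Lemma~\ref{l:flatstep}(1), $\tau(z,D/2)\ge\tau(z,D_j/2)+i/2$. So Lemma~\ref{l:flatstep}(3) at step $j_*$ gives $|\Phi_{z,D_j/2}(sw_j)|\le2^{-i/2}\nu_2$ for $|s|\le1/2$. By Cauchy's inequality, the Taylor coefficients of order at most $r$ in the direction $w_j/|w_j|$ are bounded by
$$
2^{-i/2}\nu_2(2/|w_j|)^r\le\nu_2(2\Lambda^3)^d\big(2^{-1/2}(1-2\delta)^{-d}\Lambda^{6\mu}\big)^i<\nu_1
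$$
for small $\mu,\delta,\nu_2$. Since $\mathsf k_j\le r$, Lemma~\ref{l:flatstep}(2) gives $|w_j\cdot v_j^\perp|<\delta\Lambda^{-3}|w_j|$. Hence $|w_{j+1}|=|A_{v_j}^{-1}w_j|\le|w_j|/(1-2\delta)$. This proves \eqref{e:ballistic}.

For small $\delta$ we get $|w_j|\ge\Lambda^{-9\mu i}$. We take $\mu$ so small that $\Lambda^{9\mu n_1}\le K^{1/4}$; then $|Dv|\ge K^{-5/4}$. Since $|\det D_j^{-1}D|\le\Lambda^{-3i}$, the sum of $|\det D_j^{-1}D|/|w_j|^2$ over $j$ is bounded in terms of $\Lambda$. By Lemma~\ref{l:shear} there is $\alpha$, bounded in terms of $\Lambda$, such that $D(v^\perp-\alpha v)$ is orthogonal to $Dv$. The length of this vector lies between $K^{1/4}t$ and $K^{3/4}t$.

So $z+DB(1/4)$ contains a rectangle with direction $V=Dv/|Dv|$, length $K^{-2}$, and width a fixed multiple of $|D(v^\perp-\alpha v)|$. It is a tube with time $\tau(z,D/2)$. Indeed, the first two conditions of Definition~\ref{d:tube} follow from Cauchy's inequality and Lemma~\ref{l:exit}(2). The third follows from Lemma~\ref{l:flatstep}(2) for the direction $v^\perp-\alpha v$ and Montel's theorem. The bound on the time holds since $K^{-2}VV^T\B\subset D\B/2$. If $\mathcal C=\{\pm e_2\}$, then all $D_j$ are diagonal and $V=\pm e_2$.
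\end{proof}

\subsection{Unique continuation}

A unit vector $\omega$ is an \emph{exterior normal} to a closed set at its point $z_0$ if, for some $r>0$, the open ball of radius $r$ centered at $z_0+r\omega$ misses the set.

\begin{lemm}\label{l:holmgren}
Let $g\in\mathcal S'(\R^2)$, $|\omega|=1$ and $0<c<1$. Suppose that $\hat g=0$ on $t_k\omega+B(c|t_k|)$ for a real sequence with $|t_k|\to\infty$. Then $\omega$ is not an exterior normal to $\supp g$.
\end{lemm}
\begin{proof}
Suppose that it is one, at $z_0$ with radius $r$. Put $t=|t_k|$ and $F(a)=\langle g,e^{-t(\cdot-a)^2/2}\rangle$ for $a\in\mathbb C^2$. Computing this pairing in position and in frequency, we get locally uniformly in $a$
$$
\tfrac2t\log|F(a)|\le|\Im a|^2-\max\big(\dist(\Re a,\supp g),\ \dist(-\Im a,t^{-1}\supp\hat g)\big)^2+o(1).
$$
For real $y$ near $z_0$ consider the subharmonic function $W(s)=\frac2t\log|F(y+s\omega)|+\Re(s^2)$. Up to $o(1)$, it has three bounds:
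\begin{itemize}
\item $W\le(\Re s)^2$ everywhere;
\item $W\le2r|y-z_0|$ when $0\le\Re s\le r$;
\item $W\le-c^2/4$ on a segment of the imaginary axis of length $c$, centered at $i$ or $-i$.
\end{itemize}
In the rectangle $0<\Re s<r$, $|\Im s|<2$, the harmonic measure of that segment is $\gtrsim\Re s$ near $0$. So $W\le-c'\Re s+2r|y-z_0|+o(1)$ for small $s$ with $\Re s\ge0$. Averaging over a circle of small radius $r'$ gives
$$
W(0)\le-c'r'/\pi+r'^2+2r|y-z_0|+o(1).
$$
Hence $F$ is exponentially small on a fixed real neighborhood of $z_0$. But $tF/2\pi\to g$ in distributions, so $z_0\notin\supp g$, a contradiction.
\end{proof}

Given constants $d_1,i_0$, call $\sigma\in Y$ \emph{regular for $D$} if
$$
\tau(\sigma,D^{-T})-\tau(\sigma,2^iD^{-T})\le d_1i\quad\text{for }1\le i\le i_0.
$$
Given also $C_2,C_3$, define three sets:
\begin{itemize}
\item $Z(D)$ is the union of the sets $z+DB(2\varrho)$ over the porous pairs $(z,D)$;
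\item $H(D)$ is the complement of $X+DB(1/C_3)$;
\item $I(D)$ is the complement of the union of the sets $\sigma+D^{-T}B(C_2)$ over regular $\sigma$.
\end{itemize}
The Fourier transform is normalized to be unitary.

\begin{lemm}\label{l:uc}
For all $\eta,C_2,d_1$ there exist $C_3,i_0$ such that the following holds for small $h$. If $D$ occurs in a path and $g\in L^2$ has $\supp\hat g\subset Y+D^{-T}B(C_2)$, then
\begin{equation}\label{e:uc}
\int\big(\mathbf 1_{Z(D)}-C_3\mathbf 1_{H(D)}\big)|g|^2\le\eta\|g\|^2+\int_{I(D)}|\hat g|^2.
\end{equation}
\end{lemm}
\begin{proof}
Change variables so that $D=I$. Let $\mathcal V$ be the isometric short-time Fourier transform with a smooth window supported in $B(\varrho)$. Let $\mathsf w$ be the multiple of $\langle(z,\sigma)\rangle^{-5}$ with integral $1$. Fix $C_4$ so that the Fourier transform of the window has mass at most $\eta/2$ outside $B(C_4-C_2)$. We claim that
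\begin{equation}\label{e:pointwise}
|\mathcal Vg|^2\le\tfrac\eta2\,|\mathcal Vg|^2*\mathsf w+C_3\,|\mathcal V(\mathbf 1_Hg)|^2*\mathsf w
\end{equation}
at each $(z,\sigma)$ such that $z$ is within $3\varrho$ of a porous point $z'$ and $\sigma$ is within $C_4$ of a regular point $\sigma'$. The remaining values of $\sigma$ carry mass at most $\frac\eta2\|g\|^2+\int_I|\hat g|^2$. So integrating \eqref{e:pointwise} gives \eqref{e:uc}.

Suppose that \eqref{e:pointwise} fails along a sequence with $C_3,i_0\to\infty$ and $h\to0$. Translate $z',\sigma'$ to the origin and normalize $|\mathcal Vg|^2*\mathsf w=1$ at the point of failure. Then $g$ is bounded in $\mathcal S'$, the left side of \eqref{e:pointwise} is bounded, and so $\mathbf 1_Hg\to0$ in $\mathcal S'$. Pass to a subsequence along which $g,X,Y$ converge to $g_\infty,X_\infty,Y_\infty$. Then $\supp g_\infty$ meets $B(4\varrho)$, it is contained in $X_\infty$, and $\supp\hat g_\infty$ lies within $C_2$ of $Y_\infty$.

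By regularity and a diagonal argument, there are infinitely many $i$ for which, along the subsequence, $\tau(\sigma',2^{i-1}I)-\tau(\sigma',2^iI)\le2d_1$. For these $i$ the exit maps satisfy $\sup_{\B/2}|\Phi_{\sigma',2^iI}|\ge\L, and then $i\to\infty$ along a subsequence. We obtain a limit pair $(\Phi,S)$ with $\Phi\not\equiv0$, where $S$ is the limit of $2^{-i}Y_\infty\cap\B$.

If $\Phi$ does not vanish on the line $\R\omega$, then by Lemma~\ref{l:limit}(1) some point of $\R\omega\cap\B$ is outside $S$. By Lemma~\ref{l:holmgren}, $\omega$ is then not an exterior normal to $\supp g_\infty$. By Lemma~\ref{l:limit}(2) and the hypothesis on $\mathcal C$, all exterior normals are therefore orthogonal to a single $v\in\mathcal C$. Off the support, the gradient of $\dist(\cdot,\supp g_\infty)$ is an exterior normal wherever it exists. So this Lipschitz function is constant in the direction $v$, and $\supp g_\infty$ is a union of lines parallel to $v$.

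Thus $X_\infty$ contains such a line meeting $B(4\varrho)$. By Lemma~\ref{l:limit}(1), the limit of the maps $\Phi_{z',I}$ is constant on that line. By Cauchy's inequality it is then $O(\varrho)$ on $\{tv:|t|\le1/2\}$. Since $\varrho\ll\nu_0$, this contradicts the porosity of $(z',I)$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{l:fup}}\label{s:iteration}

We will use the following observation. Let $\mathcal B_y$ be countably many operators such that $\mathcal B_y$ enlarges Fourier supports by at most a set $\mathcal E_y$. Suppose that $\sum_y\|\mathcal B_yg\|^2\le\int P|\hat g|^2$ for all $g$ with Fourier support in a given set. Then for such $g$ and all weights $W_y\ge0$,
\begin{equation}\label{e:transport}
\sum_y\int W_y|\widehat{\mathcal B_yg}|^2\le\int P(\sigma)\Big(\sup_y\sup_{\sigma+\mathcal E_y}W_y\Big)|\hat g(\sigma)|^2\,d\sigma.
\end{equation}
Indeed, if the $W_y$ are indicator functions, we may restrict $\hat g$ to the set where the supremum equals $1$ without changing the left side. The general case follows by integrating over level sets.

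Choose a real Schwartz function $\chi$ with compactly supported Fourier transform, and a lattice $\mathcal L$, such that for all $z$
$$
\sum_{y\in\mathcal L}\chi(z-y)^2=1,\qquad\sum_{|y-z|>\varrho/3}\chi(z-y)^2\le\eta.
$$
This is possible by dilation and Poisson summation. A sequence $\mathbf y=(y_j)\in\mathcal L^{n_1}$ determines a path, if we let $z_j\in X$ minimize $|D_j^{-1}z_j-y_j|$. Put $\chi_j(z)=\chi(D_j^{-1}z-y_j)$. For each $z$, the product $\prod_j\chi_j(z)^2$ is a probability distribution on the sequences $\mathbf y$.

Since $\|D_j^{-1}D_{j+1}\|\le1-\delta$, there is $C_2$ such that the sum of $B(K)$ and the Fourier supports of all $\chi_i$, $i<j$, lies in $D_j^{-T}B(C_2-1)$. Fix a large $d_1$, and take $C_3,i_0$ from Lemma~\ref{l:uc}.

Let $\mathsf q_j$ be the convolution of $\mathbf 1_{Z(D_j)}-C_3\mathbf 1_{H(D_j)}$ with a fixed band-limited probability density, rescaled by $D_j$. Applying \eqref{e:uc} to the translates of $g$, we see that it still holds with $\int\mathsf q_j|g|^2$ on the left. We take the density so concentrated that
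\begin{equation}\label{e:q}
\mathsf q_j(z)\ge\begin{cases}1-\eta,&(z_j,D_j)\text{ is porous and }\hat z\in z_j+D_jB(\varrho),\\-\eta,&\text{otherwise},\end{cases}
\end{equation}
whenever $\hat z\in X$ and $|z-\hat z|\le C_1/N$. Here we use $\|D_j^{-1}\|\lesssim N^{3/4}$.

Divide the steps into blocks of a large fixed length $n_2\ge i_0/\delta$; we may assume that $n_2$ divides $n_1$. Redefine $\mathsf q_j=0$ in the last $\lfloor\eta n_2\rfloor$ steps of each block. For large $n_2$, the Fourier supports of the $\mathsf q_i$ from all blocks before that of $j$ sum to a subset of $D_j^{-T}B(1)$. Finally fix a small $s>0$. We will show that for $\supp\hat f\subset Y+B(K)$,
\begin{equation}\label{e:upper}
\sum_{\mathbf y}\Big\|f\prod_j(1+s\mathsf q_j)\chi_j\Big\|^2\le e^{5s\eta n_1}\|f\|^2.
\end{equation}

Consider one block, with the earlier $y_i$ fixed. Let $g$ have Fourier support in the sum of $Y+B(K)$ and the Fourier supports of all earlier factors. For $j$ in the block, let $g_j$ be the product of $g$ with the functions $\chi_i$ of the block, $i<j$. Then Lemma~\ref{l:uc} applies to $g_j$ with $D=D_j$. For small $s$ we have, over the block,
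$$
\prod(1+s\mathsf q_j)^2\le1+2s\sum\mathsf q_j+s\eta n_2.
$$
Summing over the $y_j$ of the block, we obtain
$$
\sum\Big\|g\prod(1+s\mathsf q_j)\chi_j\Big\|^2\le(1+3s\eta n_2)\|g\|^2+2s\sum_j\sum_{(y_i)_{i<j}}\int_{I(D_j)}|\hat g_j|^2.
$$
Apply \eqref{e:transport} with $P=1$ to the multiplications by $\chi_j$, working backward through the block. The double sum is then at most $\int\mathcal N|\hat g|^2$. Here $\mathcal N(\sigma)$ is the largest possible number of $j$ with $\sigma_j\in I(D_j)$, over all continuations of the path through the block and all sequences starting at $\sigma$ with $\sigma_{j+1}-\sigma_j\in\supp\hat\chi_j$.

Now apply \eqref{e:transport} to whole blocks, again working backward, with $P=1+3s\eta n_2+2s\mathcal N$. To prove \eqref{e:upper} it suffices to show that the sum of $\mathcal N$ over the blocks is at most $\eta n_1$, along every path and every sequence of frequencies allowed by the Fourier supports.

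Such a sequence starts within $K$ of some $\sigma_*\in Y$, and all the frequencies involved at step $j$ lie in $\sigma_*+D_j^{-T}B(C_2)$. So only the steps at which $\sigma_*$ is not regular are counted. For any continuation of the path we have $2^iD_j^{-T}\B\subset D_{j+i/\delta}^{-T}\B$. The maximal inequality for the decrements of $j\mapsto\tau(\sigma_*,D_j^{-T})$ therefore shows that in a block starting with the matrix $D$,
$$
\mathcal N\le\frac C{\delta d_1}\Big(\tau(\sigma_*,D^{-T})-\tau(\sigma_*,\Lambda^{6n_2}D^{-T})\Big).
$$
Along the actual path, the ellipsoids $D_j^{-T}\B$ contain $\Lambda^{6n_2}D^{-T}\B$ after $C/\delta$ blocks. The sum of $\mathcal N$ over the blocks is thus at most $C\lh/(\delta^2d_1)+Cn_2/\delta$, where $C$ does not depend on $d_1$. This is at most $\eta n_1$ for large $d_1$ and small $h$, which proves \eqref{e:upper}.

Finally, let $z$ be within $C_1/N$ of $\hat z\in X_0$, and choose $\mathbf y$ at random with the distribution $\prod\chi_j(z)^2$. If $|D_j^{-1}z-y_j|\le\varrho/3$, then $\hat z\in z_j+D_jB(\varrho)$. By Markov's inequality, with probability at least $1/2$ this fails for at most $2\eta n_1$ steps. In that event the definition of $X_0$ and \eqref{e:q} give $\sum_j\mathsf q_j(z)\ge16\eta n_1$. For small $s$ it follows that
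$$
\sum_{\mathbf y}\prod_j(1+s\mathsf q_j(z))^2\chi_j(z)^2\ge\tfrac12e^{30s\eta n_1}.
$$
Together with \eqref{e:upper} this gives
$$
\|f\|_{L^2(X_0+B(C_1/N))}^2\le2e^{-25s\eta n_1}\|f\|^2.
$$
Since $n_1\asymp\lh$, Proposition~\ref{l:fup}(2) follows. \qed

\end{document}
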